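\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbf G}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Orbit equivalences between toral actions are affine}
\author{Claude}
\date{Autonomous unpublished manuscript}

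\begin{abstract}
Let $\Gamma<\GL_n(\Z)$ and $\Lambda<\GL_m(\Z)$ be groups whose Zariski closures have identity components that are semisimple, absolutely irreducible and without compact factors. We prove that every stable orbit equivalence between $\Gamma\curvearrowright\T^n$ and $\Lambda\curvearrowright\T^m$ comes from an affine conjugacy. No higher rank or property (T) assumption is made, and the groups may be free. In particular, the orbit equivalence relation of $\SL_2(\Z)\curvearrowright\T^2$ has outer automorphism group $\Z/2\Z$, and the II$_1$ factors $L(\Z^2\rtimes\Gamma)$, with $\Gamma<\GL_2(\Z)$ non-amenable, are classified up to stable isomorphism by the conjugacy class of $\Gamma$.
\end{abstract}

\maketitle

\section{Introduction}

Every subgroup $\Gamma<\GL_n(\Z)$ acts on the torus $\T^n=\R^n/\Z^n$. This action is essentially free and preserves the Haar probability measure $\mu$. We write $\cR_\Gamma$ for its orbit equivalence relation. Given another group $\Lambda<\GL_m(\Z)$, a {\it homomorphism} from $\cR_\Gamma$ to $\cR_\Lambda$ is a measurable map $\theta:\T^n\to\T^m$ with $\theta(\Gamma x)\subset\Lambda\theta(x)$ for almost every $x$. When both actions are ergodic, a {\it stable orbit equivalence} is a non-singular isomorphism $\theta:A\to A'$ between non-null sets $A\subset\T^n$ and $A'\subset\T^m$ which carries ${\cR_\Gamma}_{|A}$ onto ${\cR_\Lambda}_{|A'}$. Its {\it index} is $\mu(A')/\mu(A)$. The indices that occur for $\Lambda=\Gamma$ form the {\it fundamental group} of $\cR_\Gamma$. The {\it outer automorphism group} $\Out(\cR_\Gamma)$ is the group of automorphisms of $\cR_\Gamma$ modulo those which preserve almost every orbit.

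For lattices of higher rank, these objects are understood thanks to Zimmer's cocycle superrigidity theorem \cite{Zi84} and the work of Furman \cite{Fu99,Fu05}. Much less is known about $\SL_2(\Z)\curvearrowright\T^2$ and its restrictions to subgroups, although these actions underlie Popa's first example of a II$_1$ factor with trivial fundamental group \cite{Po06} and the constructions of orbit inequivalent actions in \cite{GP05,Io11b}. Two basic problems are to compute $\Out(\cR_{\SL_2(\Z)})$, which is countable by \cite{Po06}, and to decide which non-amenable subgroups of $\SL_2(\Z)$ give orbit equivalent actions.

In this article we solve both problems. Our first step resembles an idea from Ioana's work on compact actions \cite{Io18}: a homomorphism of equivalence relations pulls back the structure of the target near the diagonal to an almost invariant structure on the source.

To state the main result we need two definitions. We call $\Gamma<\GL_n(\Z)$, $n\geq2$, {\it admissible} if the identity component $\GG$ of its Zariski closure is semisimple, acts irreducibly on $\CC^n$, and $\GG(\R)$ has no compact factors. Examples are all non-amenable subgroups of $\GL_2(\Z)$ and all Zariski dense subgroups of $\SL_n(\Z)$ or $\mathrm{Sp}_{2n}(\Z)$. An admissible group has no finite orbit on the non-trivial characters of $\T^n$, so it acts ergodically. Next, let $\Gr_j(\CC^m)$ be the Grassmannian of $j$-dimensional subspaces. We call a measurable cocycle $c:\Gamma\times\T^n\to\GL_m(\Z)$ {\it strongly irreducible} if for no $0<j<m$ is there a measurable map $\eta:\T^n\to\Prob(\Gr_j(\CC^m))$ satisfying $\eta_{\gamma x}=c(\gamma,x)_*\eta_x$ almost everywhere.

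\begin{main}\label{A}
Let $\Gamma<\GL_n(\Z)$ be admissible and let $\Lambda<\GL_m(\Z)$ be any subgroup, $m\geq2$. Let $c:\Gamma\times\T^n\to\Lambda$ be a strongly irreducible cocycle. Let $\theta:\T^n\to\T^m$ be a measurable map such that $\theta_*\mu$ has no atoms and $\theta(\gamma x)=c(\gamma,x)\theta(x)$, for all $\gamma\in\Gamma$ and almost every $x$.

Then $m=n$, and there are $B\in M_n(\Z)$ with $\det B\neq0$ and $b\in\T^n$ such that $\theta(x)\in\Lambda(Bx+b)$ for almost every $x$. Moreover, $B\Gamma B^{-1}$ is contained in $\Lambda$ and fixes $b$.
\end{main}

The cocycle of a stable orbit equivalence between admissible actions is always strongly irreducible. This gives a complete classification.

\begin{mcor}\label{B}
Let $\Gamma<\GL_n(\Z)$ and $\Lambda<\GL_m(\Z)$ be admissible, and let $\theta:A\to A'$ be a stable orbit equivalence between $\Gamma\curvearrowright\T^n$ and $\Lambda\curvearrowright\T^m$. Then $m=n$ and $\theta$ has index $1$. Moreover, there are $B\in\GL_n(\Z)$ with $B\Gamma B^{-1}=\Lambda$ and a $\Lambda$-fixed point $b\in\T^n$ such that $\theta(x)\in\Lambda(Bx+b)$ for almost every $x\in A$.
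\end{mcor}

For free subgroups of $\SL_2(\Z)$, Gaboriau's theory of cost \cite{Ga00} shows that $\cR_\Gamma$ determines the rank of $\Gamma$. Arguments based on relative property (T), as in \cite{Po06,GP05}, separate actions up to a countable ambiguity. Neither method distinguishes two given subgroups of the same rank.

\begin{remark}
It is essential that both actions in Corollary \ref{B} are toral. If $\Gamma$ is free, one can replace a free generator by any transformation with the same orbits, so $\cR_\Gamma$ is generated by many other actions. Cocycles can also be prescribed arbitrarily on free generators, so there is no cocycle superrigidity. The rigidity in Theorem \ref{A} comes from the presence of the map $\theta$.
\end{remark}

Denote by $\Fix(\Gamma)<\T^n$ the group of $\Gamma$-fixed points and by $N(\Gamma)$ the normalizer of $\Gamma$ in $\GL_n(\Z)$.

\begin{mcor}\label{C}
If $\Gamma<\GL_n(\Z)$ is admissible, then $\cR_\Gamma$ has trivial fundamental group and
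$$\Out(\cR_\Gamma)\cong\Fix(\Gamma)\rtimes\big(N(\Gamma)/\Gamma\big).$$
In particular, $\Out(\cR_{\SL_2(\Z)})\cong\Z/2\Z$ and $\Out(\cR_{\GL_2(\Z)})$ is trivial.
\end{mcor}

Outer automorphism groups for toral actions of higher rank lattices were computed in \cite{Fu05}. To our knowledge, it was not known whether $\Out(\cR_{\SL_2(\Z)})$ is finite. Actions of free groups with trivial outer automorphism group were shown to exist in \cite{PV10,Ga11}. Explicit computations for treeable equivalence relations were made in \cite{Io16}, using compact actions with spectral gap. That method uses small translations commuting with the action, which do not exist in our setting.

Combined with the uniqueness theorems for Cartan subalgebras of Popa and Vaes \cite{PV14a,PV14b}, Corollary \ref{B} classifies the associated group factors.

\begin{mcor}\label{D}
Let $\Gamma<\GL_n(\Z)$ and $\Lambda<\GL_m(\Z)$ be admissible, and let $t>0$. Assume that $\Gamma$ embeds in a hyperbolic group, which is automatic if $n=2$. Then $L(\Z^n\rtimes\Gamma)\cong L(\Z^m\rtimes\Lambda)^t$ if and only if $t=1$, $m=n$, and $\Gamma$ and $\Lambda$ are conjugate in $\GL_n(\Z)$.
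\end{mcor}

Thus $L(\Z^2\rtimes\Gamma)$ has trivial fundamental group for every non-amenable $\Gamma<\SL_2(\Z)$. For finitely generated $\Gamma$ this goes back to \cite{Po06}, where the proof relies on the first $\ell^2$-Betti number being finite and non-zero.

Finally, in dimension two the irreducibility assumption can be removed from Theorem \ref{A}, and we can describe all homomorphisms.

\begin{mcor}\label{E}
Let $\Gamma,\Lambda<\GL_2(\Z)$, with $\Gamma$ non-amenable, and let $\theta$ be a homomorphism from $\cR_\Gamma$ to $\cR_\Lambda$. Then there are $B\in M_2(\Z)$ and $b\in\T^2$ such that $\theta(x)\in\Lambda(Bx+b)$ almost everywhere, and either $B=0$, or $\det B\neq0$ and $B\Gamma B^{-1}\subset\Lambda$. Moreover, $\cR_\Gamma$ is Borel reducible to $\cR_\Lambda$ if and only if $\Gamma$ and $\Lambda$ are conjugate in $\GL_2(\Z)$.
\end{mcor}

\subsection{Comments on the proof of Theorem \ref{A}}
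Since $c(\gamma,\cdot)$ takes countably many values, it takes the same value at most pairs of nearby points. In \cite[Lemma 2.1]{Io18}, which builds on work of Hjorth, Kechris and Epstein--Tsankov, this is used to turn the invariant partitions of a modular action into almost invariant vectors near the diagonal of the source. These are then replaced by invariant vectors, from which an algebraic object, an open subgroup, is extracted. Our proof has a loosely similar outline. The related device of comparing a cocycle with its small translates appears in \cite{Io11a,Fu11,Io16}.

In place of partitions, we pull back the linear structure of $\T^m$ near the diagonal. That is, we study the increments $w(x,v)=\theta(x+v)-\theta(x)$ for small $v$, viewed as vectors in $\R^m$. They satisfy $w(\gamma x,\gamma v)=c(\gamma,x)w(x,v)$ for most $x$. A large matrix of determinant $\pm1$ moves most directions close to a hyperplane. Using this, we find $v_k\to0$ such that $w(x,v_k)$ nearly lies in a hyperplane which does not change when $x$ moves at the scale of $v_k$. By equivariance, the same holds for each $\gamma v_k$.

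When $m=2$, this says that $\theta$ sends certain small parallelograms to quadrilaterals whose opposite sides are almost parallel. Such a quadrilateral is almost a parallelogram, so $\theta$ is almost additive. In general, we show that the maps $a\mapsto w(x,av_k)$ on $M_n(\Z)$ become, after rescaling, polynomial on the cosets of a finite index subgroup (Lemma \ref{poly}). Since only directions and ratios of increments are used, no regularity or integrability of $\theta$ or $c$ is needed.

The group $M_n(\Z)$ is a $\Gamma$-module of finite rank, so the limiting polynomials intertwine $c$ with a finite dimensional representation of $\Gamma$. This is the conclusion that cocycle superrigidity provides in higher rank. We finish in the spirit of \cite{Fu99,Fu05}, with the measure classification of Benoist and Quint \cite{BQ13} in place of Ratner's theorem.

\subsection{Organization of the paper}
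Section 2 collects the lemmas and quoted results that we need. Theorem \ref{A} is proved in Section 3, and the corollaries are deduced in Section 4.

\section{Ingredients for the proof of Theorem \ref{A}}

In Sections 2 and 3 we keep the assumptions of Theorem \ref{A} and put $X=\T^n$. We write $|\cdot|$ for Euclidean norms and $[u]\in\PP(W)$ for the line spanned by a non-zero vector $u\in W$. A property of $x\in X$ depending on $k$ holds {\it with high probability} if the measure of the set where it holds tends to $1$ as $k\to\infty$.

\subsection{Invariant measures}
We quote two results. The first is Furstenberg's form of the Borel density theorem, see \cite{F76} and \cite[Section 3.2]{Zi84}.

\begin{theorem}\label{density}
Let $\GG$ be a connected semisimple real algebraic group without compact factors, $\Gamma_0<\GG(\R)$ a Zariski dense subgroup, and $W$ a finite dimensional rational representation of $\GG$. Then every $\Gamma_0$-invariant probability measure on a Grassmannian of $W$ is concentrated on the $\GG$-invariant subspaces.
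\end{theorem}

The second is the special case for invariant measures of \cite[Theorem 1.1]{BQ13}.

\begin{theorem}\label{BQ}
Let $H$ be a real Lie group, $\Delta<H$ a lattice, and $\Gamma_0<H$ a finitely generated subgroup. Assume that the Zariski closure of $\mathrm{Ad}(\Gamma_0)$ is Zariski connected, semisimple and without compact factors. Then every ergodic $\Gamma_0$-invariant probability measure on $H/\Delta$ is concentrated on one orbit of its stabilizer in $H$.
\end{theorem}

\subsection{Increments}
For $x,v\in X$, let $w(x,v)\in[-\frac12,\frac12)^m$ be the representative of $\theta(x+v)-\theta(x)$. Let $V$ be the set of $v\in X$ such that $w(x,\gamma v)\neq0$ for all $\gamma\in\Gamma$ and almost every $x$. This set is $\Gamma$-invariant. It is conull by Fubini's theorem, because $\theta_*\mu$ has no atoms. The next lemma is our counterpart of \cite[Lemma 2.1]{Io18}.

\begin{lemma}\label{incr}
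Let $v_k,v_k'\to0$ in $X$ and let $\gamma\in\Gamma$. Then, with high probability,
\begin{enumerate}
\item $c(\gamma,x+v_k)=c(\gamma,x)$,
\item $w(x,v_k+v_k')=w(x,v_k)+w(x+v_k,v_k')$,
\item $w(\gamma x,\gamma v_k)=c(\gamma,x)w(x,v_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Translation is continuous for convergence in measure. Since $\Lambda$ is discrete, this gives (1). It also shows that both sides of (2) and of (3) tend to $0$ in measure. The two sides of (2) are always congruent modulo $\Z^m$, and the two sides of (3) are congruent almost everywhere on the set where (1) holds. Hence they are equal with high probability.
\end{proof}

By an {\it extension} we mean a probability measure preserving action $\Gamma\curvearrowright(Z,\zeta)$ on a standard space, together with an equivariant measure preserving map $Z\to X$. We view $c$ as a cocycle over $Z$. Since $X$ is ergodic, a non-null invariant subset of an extension, with normalized measure, is an extension. So is almost every ergodic component.

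\begin{lemma}\label{limit}
Let $\Gamma\times\Lambda$ act by homeomorphisms on a compact metric space $(Q,d)$. Let $\Gamma$ act on $X\times Q$ by $\gamma(x,q)=(\gamma x,(\gamma,c(\gamma,x))q)$. Let $f_k:X\to Q$ be measurable maps such that
$$d\big(f_k(\gamma x),(\gamma,c(\gamma,x))f_k(x)\big)\to0\quad\text{in measure, for all }\gamma\in\Gamma.$$
If $\zeta$ is a weak$^*$ limit of the measures $\zeta_k=(\mathrm{id},f_k)_*\mu$, then $(X\times Q,\zeta)$ is an extension.
\end{lemma}

\begin{proof}
All the measures $\zeta_k$ and $\zeta$ project to $\mu$. Let $\psi\in C(X\times Q)$ and $\gamma\in\Gamma$. The hypothesis gives $\int(\psi\circ\gamma-\psi)\,d\zeta_k\to0$. We have
$$(\psi\circ\gamma)(x,q)=\sum_{\lambda\in\Lambda}{\bf 1}_{\{c(\gamma,\cdot)=\lambda\}}(x)\,\psi(\gamma x,(\gamma,\lambda)q).$$
Truncating this sum and approximating the indicator functions in $L^1(\mu)$ by continuous functions, we get $\int\psi\circ\gamma\,d\zeta_k\to\int\psi\circ\gamma\,d\zeta$. Thus $\zeta$ is invariant.
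\end{proof}

\subsection{Strong irreducibility}

\begin{lemma}\label{irr}
The following hold.
\begin{enumerate}
\item Let $Z$ be an extension and $0<j<m$. There is no measurable assignment of a non-empty finite set $\mathcal M(z)$ of $j$-dimensional subspaces of $\R^m$, or of $\CC^m$, with $\mathcal M(\gamma z)=c(\gamma,z)\mathcal M(z)$. In particular, a measurable field of subspaces with $D(\gamma z)=c(\gamma,z)D(z)$ has dimension $0$ or $m$ at almost every point.
\item For all $R,\varepsilon>0$, there is $g\in\Gamma$ with $\mu\{x:\|c(g,x)\|\leq R\}<\varepsilon$.
\item The restriction of $c$ to a finite index subgroup is strongly irreducible.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) After complexifying if necessary, integrate the uniform measures on the sets $\mathcal M(z)$ over the fibers of $Z\to X$. This produces a map $\eta$ excluded by strong irreducibility. For the last assertion, restrict to the invariant set where $\dim D(z)=j$.

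(2) Let $K=\{\lambda\in\Lambda:\|\lambda\|\leq R\}$, a finite set. Let $\pi$ be the unitary representation on $L^2(X\times\Lambda)$ given by the action $\gamma(x,\lambda)=(\gamma x,c(\gamma,x)\lambda)$. If (2) fails, then $\langle\pi(g){\bf 1}_{X\times\{e\}},{\bf 1}_{X\times K}\rangle\geq\varepsilon$ for all $g$. So the vector $\xi$ of least norm in the closed convex hull of $\pi(\Gamma){\bf 1}_{X\times\{e\}}$ is invariant and non-zero. By ergodicity, $\sum_\lambda|\xi(x,\lambda)|^2$ is constant. For a fixed line $\ell\subset\CC^m$, the measures $\|\xi\|_2^{-2}\sum_\lambda|\xi(x,\lambda)|^2\delta_{\lambda\ell}$ contradict strong irreducibility.

(3) If $\eta$ is equivariant for a finite index subgroup, then the measure $\int\delta_x\otimes\eta_x\,d\mu(x)$ on $X\times\Gr_j(\CC^m)$ has a finite $\Gamma$-orbit. Averaging this orbit and disintegrating over $X$ gives a $\Gamma$-equivariant map.
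\end{proof}

We say that lines $\ell_1,\dots,\ell_N$ in $\R^m$ are in {\it general position} if any $m$ or fewer of them are linearly independent. The next proof adapts Furstenberg's argument that stationary measures vanish on proper subspaces \cite{F63}.

\begin{lemma}\label{general}
Let $(Z,\zeta)$ be an extension, and let $\ell_\gamma:Z\to\PP(\R^m)$, $\gamma\in\Gamma$, be measurable maps with $\ell_{g\gamma}(gz)=c(g,z)\ell_\gamma(z)$. Then for all $N\geq1$ and $\varepsilon>0$ there are $\gamma_1,\dots,\gamma_N\in\Gamma$ such that $\ell_{\gamma_1}(z),\dots,\ell_{\gamma_N}(z)$ are in general position on a set of measure greater than $1-\varepsilon$.
\end{lemma}

\begin{proof}
Fix a probability measure $\sigma$ on $\Gamma$ with full support. The measures $\sigma_k=\frac1k\sum_{i=1}^k\sigma^{*i}$ satisfy $\|\sigma*\sigma_k-\sigma_k\|_1\to0$. For a finite set $I\subset\Gamma$, let $H_I(z)$ be the span of the lines $\ell_\gamma(z)$, $\gamma\in I$. The countably many functions $z\mapsto\sigma_k\{\gamma:\ell_\gamma(z)\subset H_I(z)\}$ are bounded by $1$ and depend affinely on $\sigma_k$. By weak compactness in $L^2$ and Mazur's lemma, we can replace $(\sigma_k)$ by a sequence of convex combinations of its tails so that all these functions converge almost everywhere. We still have $\|\sigma*\sigma_k-\sigma_k\|_1\to0$.

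For any subspace $H$, the lines $\ell_\gamma(z)$ contained in $H$ span some $H_I(z)$. Hence, for almost every $z$, the limit
$$p_z(H)=\lim_k\sigma_k\{\gamma:\ell_\gamma(z)\subset H\}$$
exists for every subspace $H\subset\R^m$. Since $\ell_{g\gamma}(z)=c(g^{-1},z)^{-1}\ell_\gamma(g^{-1}z)$, we have
\begin{equation}\label{stationary}
p_z(H)=\sum_{g\in\Gamma}\sigma(g)\,p_{g^{-1}z}\big(c(g^{-1},z)H\big).
\end{equation}

{\bf Claim.} For almost every $z$, we have $p_z(H)=0$ for all $H\neq\R^m$.

{\it Proof of the claim.} Let $j\geq1$ be the least integer for which the function $h(z)=\sup_{\dim H=j}p_z(H)=\sup_{|I|\leq j}p_z(H_I(z))$ is not almost everywhere zero. Suppose that $j<m$. By minimality of $j$, the intersection of two distinct $j$-dimensional subspaces has $p_z$-value $0$. Thus $\sum_{\dim H=j}p_z(H)\leq1$. So if $h(z)>0$, the supremum is attained on a non-empty finite set $\mathcal M(z)$.

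By \eqref{stationary}, $h(z)\leq\sum_g\sigma(g)h(g^{-1}z)$. Both sides have the same integral, so they are equal. By strict convexity of $L^2(Z)$, the function $h$ is invariant. Now \eqref{stationary} gives $c(g^{-1},z)\mathcal M(z)\subset\mathcal M(g^{-1}z)$ for all $g$, and equality follows by the cocycle identity. This contradicts Lemma \ref{irr}(1) for the extension $\{h>0\}$, and proves the claim.

We now choose $\gamma_1,\dots,\gamma_N$ inductively. Suppose that $\gamma_1,\dots,\gamma_i$ are chosen. Let $Z_\gamma$ be the set of $z$ such that $\ell_\gamma(z)\subset H_I(z)$ for some $I\subset\{\gamma_1,\dots,\gamma_i\}$ with $|I|<m$. The claim and dominated convergence give $\sum_\gamma\sigma_k(\gamma)\zeta(Z_\gamma)\to0$. We may therefore choose $\gamma_{i+1}$ with $\zeta(Z_{\gamma_{i+1}})<\varepsilon/N$.
\end{proof}

\subsection{Approximate polynomials}
For $F:\Z^r\to\R^m$ and $a\in\Z^r$, put $\partial_aF(b)=F(b+a)-F(b)$. We call $F$ a {\it quasi-polynomial} if, for some $N\geq1$, it is given by a polynomial on each coset of $N\Z^r$. For a subspace $E\subset\R^m$, put $\angle(u,E)=\dist(u,E)/|u|$, with $\angle(0,E)=0$.

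The exact difference equations in the following proof are of the kind studied by Dahmen and Micchelli \cite{DM88}. We need an approximate version in which nothing is assumed about the size of the functions.

\begin{lemma}\label{poly}
Let $\Sigma\subset\Z^r$, let $E_a\subset\R^m$, $a\in\Sigma$, be subspaces, and let $F_k:\Z^r\to\R^m$ be maps. Assume that
\begin{enumerate}
\item $\angle(\partial_aF_k(b),E_a)\to0$, for all $a\in\Sigma$ and $b\in\Z^r$,
\item $\bigcap\{E_a:a\in\Sigma,\ \langle a,b\rangle\neq0\}=\{0\}$, for every non-zero $b\in\R^r$,
\item there is $a_0\in\Z^r$ with $F_k(a_0)\neq0$ for all $k$.
\end{enumerate}
Then there are $t_k>0$ such that a subsequence of $F_k/t_k$ converges pointwise to a non-zero quasi-polynomial.
\end{lemma}

\begin{proof}
Call a finite set $A\subset\Sigma$ {\it transverse} if $\bigcap_{a\in A}E_a=\{0\}$. In this case $u\mapsto\max_{a\in A}\dist(u,E_a)$ is a norm on $\R^m$. Put $\partial_A=\prod_{a\in A}\partial_a$. For each $a\in A$, the vector $\partial_AF_k(b)$ is a signed sum of values of $\partial_aF_k$, one for each edge parallel to $a$ of the parallelepiped with vertices $b+\sum_{a'\in A'}a'$, $A'\subset A$. Therefore (1) implies that, for transverse $A$ and fixed $b$,
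\begin{equation}\label{cube}
|\partial_AF_k(b)|\leq o(1)\max_{A'\subset A}\Big|F_k\Big(b+\sum_{a\in A'}a\Big)\Big|.
\end{equation}

By (2) and compactness of the unit sphere, there are transverse sets $A_1,\dots,A_s$ and $\kappa>0$ such that
\begin{equation}\label{cover}
\text{for every $b\in\R^r$ there is $i$ with $|\langle a,b\rangle|\geq\kappa|b|$ for all $a\in A_i$.}
\end{equation}
Let $b\in\Z^r$ and choose $A=A_i$ as in \eqref{cover}. Choose signs $\epsilon_a$ with $\langle\epsilon_aa,b\rangle\leq-\kappa|b|$. If $A'\subset A$ is non-empty and $u=\sum_{a\in A'}\epsilon_aa$, then $|b+u|^2\leq|b|^2-2\kappa|b|+|u|^2$. Hence there is $R\geq|a_0|$, independent of $b$, such that $|b+u|<|b|$ for all these $u$ whenever $|b|>R$.

The point $b$ and the points $b+u$ are the vertices of a parallelepiped as in \eqref{cube}. So for $|b|>R$ and all large $k$,
$$|F_k(b)|\leq2^{|A|+1}\max\{|F_k(b')|:b'\in\Z^r,\ |b'|<|b|\}.$$
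Put $t_k=\max_{|b|\leq R}|F_k(b)|>0$. By induction on $|b|$, the sequence $F_k(b)/t_k$ is bounded for every $b$. A subsequence of $F_k/t_k$ thus converges pointwise to some $F\neq0$. By \eqref{cube}, $\partial_{A_i}F=0$ for all $i$.

Identify the group algebra $\CC[\Z^r]$ with the algebra generated by the translation operators, and let $J$ be the ideal generated by $\partial_{A_1},\dots,\partial_{A_s}$. Suppose that a homomorphism $\chi:\Z^r\to\CC^*$ annihilates $J$. Then each $A_i$ contains some $a_i$ with $\chi(a_i)=1$. By \eqref{cover}, no non-zero vector is orthogonal to all of $a_1,\dots,a_s$. So these elements generate a finite index subgroup of $\Z^r$, and there are finitely many possibilities for it. Hence there is $N\geq1$ such that $\chi^N=1$ for every such $\chi$. By the Nullstellensatz, $J$ contains a power of $\partial_{Ne}$ for each standard basis vector $e$. Since $J$ annihilates $F$, the map $F$ is polynomial on each coset of $N\Z^r$.
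\end{proof}

\section{Proof of Theorem \ref{A}}

Two affine maps between tori that agree on a non-null set are equal, since a proper closed subgroup of a torus is null. We first record a consequence of this.

\begin{lemma}\label{affine}
Let $\Gamma,\Lambda<\GL_n(\Z)$ be any subgroups, and let $\alpha(x)=Bx+b$, where $B\in M_n(\Z)$, $\det B\neq0$ and $b\in\T^n$. Suppose that $\alpha$ is a homomorphism from $\cR_\Gamma$ to $\cR_\Lambda$.
\begin{enumerate}
\item The group $B\Gamma B^{-1}$ is contained in $\Lambda$ and fixes $b$.
\item If $\alpha(x')\in\Lambda\alpha(x)$ implies $x'\in\Gamma x$ for all $x,x'$ in a conull set, then $B\in\GL_n(\Z)$ and $B\Gamma B^{-1}=\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given $\gamma\in\Gamma$, there is $\lambda\in\Lambda$ with $\alpha\gamma=\lambda\alpha$ on a non-null set, hence everywhere. Thus $B\gamma=\lambda B$ and $\lambda b=b$.

(2) If $u\in\T^n$ and $Bu=0$, then $x+u\in\Gamma x$ almost everywhere. So translation by $u$ equals an element of $\Gamma$, and $u=0$. Hence $B\in\GL_n(\Z)$. For $\lambda\in\Lambda$ we have $\alpha^{-1}\lambda\alpha(x)\in\Gamma x$ almost everywhere. So $\alpha^{-1}\lambda\alpha\in\Gamma$, and therefore $B^{-1}\lambda B\in\Gamma$.
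\end{proof}

{\bf Proof of Theorem \ref{A}.}
The last assertion of the theorem follows from the others by Lemma \ref{affine}(1). By Lemma \ref{irr}(3), we may therefore replace $\Gamma$ with $\Gamma\cap\GG$. From now on, $\Gamma$ is Zariski dense in the connected group $\GG$.

\medskip
{\bf Step 1.} {\it For every $\varepsilon>0$ there is a measurable map $E:X\to\Gr_{m-1}(\R^m)$ with countable range such that every neighborhood of $0$ contains some $v\in V$ with}
\begin{equation}\label{step1}
\mu\{x:\angle(w(x,v),E(x))>\varepsilon\}\leq4\varepsilon.
\end{equation}

Choose $u_k\in V$ with $u_k\to0$. Let $\Gamma\times\Lambda$ act on $\PP(\R^m)^\Gamma$ by $(g,\lambda)(\ell_\gamma)_\gamma=(\lambda\ell_{g^{-1}\gamma})_\gamma$. By Lemma \ref{incr}(3), the maps $x\mapsto([w(x,\gamma u_k)])_\gamma$ satisfy the hypothesis of Lemma \ref{limit}. After passing to a subsequence, we obtain an extension $(X\times\PP(\R^m)^\Gamma,\zeta)$. Fix $N\geq\max\{m,m/\varepsilon\}$ and apply Lemma \ref{general} to the coordinate maps, to get $\gamma_1,\dots,\gamma_N$.

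For $\delta>0$, consider the following open condition on $N$ lines: unit vectors on any $m$ of them have determinant of absolute value greater than $m\delta$. If $\delta$ is small, then $\ell_{\gamma_1},\dots,\ell_{\gamma_N}$ satisfy it on a set of $\zeta$-measure greater than $1-\varepsilon$. By weak$^*$ convergence, for all large $k$ the lines $[w(x,\gamma_iu_k)]$ satisfy it on a set $X_k$ with $\mu(X_k)>1-\varepsilon$.

If $m$ unit vectors all have inner product at most $\delta$ in absolute value with one unit vector $e$, then their determinant is at most $m\delta$ in absolute value. Consequently, for $x\in X_k$ and every unit vector $e$, fewer than $m$ indices $i$ satisfy
\begin{equation}\label{bad}
|\langle w(x,\gamma_iu_k),e\rangle|\leq\delta\,|w(x,\gamma_iu_k)|.
\end{equation}

Each $\lambda\in\Lambda$ has determinant $\pm1$, so its least singular value is at most $1$. The singular value decomposition provides a unit vector $e_\lambda$ and a hyperplane $P_\lambda$ such that
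\begin{equation}\label{svd}
|\lambda u|\geq\|\lambda\|\,|\langle u,e_\lambda\rangle|\quad\text{and}\quad\dist(\lambda u,P_\lambda)\leq|u|,\quad\text{for all }u\in\R^m.
\end{equation}
By Lemma \ref{irr}(2), there is $g\in\Gamma$ such that $\|c(g,x)\|>1/(\delta\varepsilon)$ outside a set of measure $\varepsilon$. Define $E$ by $E(gx)=P_{c(g,x)}$. This map does not depend on $k$.

Let $k$ be large. Averaging over the indices, we find $i$ such that \eqref{bad}, with $e=e_{c(g,x)}$, holds on a set of measure at most $\varepsilon+m/N\leq2\varepsilon$. Put $v=g\gamma_iu_k\in V$. By Lemma \ref{incr}(3), $w(gx,v)=c(g,x)w(x,\gamma_iu_k)$ outside a set of measure $\varepsilon$. So, outside a set of measure $4\varepsilon$, \eqref{svd} gives
$$\angle(w(gx,v),E(gx))\leq\frac{1}{\delta\|c(g,x)\|}<\varepsilon.$$
This proves \eqref{step1}. Since there are finitely many $\gamma_i$, the point $v$ tends to $0$ as $k\to\infty$.

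\medskip
Let $\mathcal P_d$ be the space of polynomial maps $M_n(\R)\to\R^m$ of degree at most $d$. Let $\Gamma$ act on $X\times\PP(\mathcal P_d)$ by $\gamma(x,[P])=(\gamma x,[c(\gamma,x)P(\gamma^{-1}\,\cdot\,)])$.

\medskip
{\bf Step 2.} {\it For some $d$, there is a $\Gamma$-invariant probability measure on $X\times\PP(\mathcal P_d)$ which projects to $\mu$.}

Put $L=M_n(\Z)\cong\Z^{n^2}$, and view $\Gamma$ as a subset of $L$. Apply Step 1 with $\varepsilon=1/k$ to get a map $E_k$. Then choose a corresponding $v_k\in V$ so small that $v_k\to0$ and $\mu\{x:E_k(x+av_k)\neq E_k(x)\}<1/k$ for all $a\in L$ with $|a|\leq k$. For $a\in L$ and $\gamma\in\Gamma$, define
$$F_{k,x}(a)=w(x,av_k)\quad\text{and}\quad E_{k,\gamma}(x)=c(\gamma,\gamma^{-1}x)E_k(\gamma^{-1}x).$$
Since $v_k\in V$, we have $F_{k,x}(\gamma)\neq0$ almost everywhere. For fixed $g,\gamma\in\Gamma$ and $a\in L$, the cocycle identity and Lemma \ref{incr}(3) give, with high probability,
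\begin{equation}\label{equiv}
E_{k,g\gamma}(gx)=c(g,x)E_{k,\gamma}(x)\quad\text{and}\quad F_{k,gx}(ga)=c(g,x)F_{k,x}(a).
\end{equation}

We claim that
\begin{equation}\label{angles}
\angle\big(\partial_\gamma F_{k,x}(a),E_{k,\gamma}(x)\big)\to0\quad\text{in measure, for all }\gamma\in\Gamma,\ a\in L.
\end{equation}
Indeed, put $y=\gamma^{-1}x$ and $y_k=y+\gamma^{-1}av_k$. Both points have distribution $\mu$. With high probability, $E_k(y_k)=E_k(y)$ and, by Lemma \ref{incr},
$$\partial_\gamma F_{k,x}(a)=w(x+av_k,\gamma v_k)=w(\gamma y_k,\gamma v_k)=c(\gamma,y)w(y_k,v_k).$$
The quantity in \eqref{angles} is then at most $\|c(\gamma,y)\|\,\|c(\gamma,y)^{-1}\|\,\angle(w(y_k,v_k),E_k(y_k))$. This tends to $0$ in measure by \eqref{step1}.

Let $\mathcal K$ be the family of finite subsets of $L$ which meet $\Gamma$. Consider the compact metrizable space
$$Q=\Gr_{m-1}(\R^m)^\Gamma\times\prod_{K\in\mathcal K}\PP\big((\R^m)^K\big).$$
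A pair $(g,\lambda)\in\Gamma\times\Lambda$ acts on $Q$ as follows. It sends $(E_\gamma)_\gamma$ to $(\lambda E_{g^{-1}\gamma})_\gamma$, and it sends the class of a function $F$ on $K$ to the class of the function $\lambda F(g^{-1}\,\cdot\,)$ on $gK$. By \eqref{equiv}, the maps
$$f_k(x)=\big((E_{k,\gamma}(x))_\gamma,([F_{k,x}|_K])_K\big)$$
satisfy the hypothesis of Lemma \ref{limit}. Passing to a subsequence, we obtain an extension $(Z,\zeta)$, where $Z=X\times Q$. Denote the coordinates of $z\in Z$ by $x$, $E_\gamma(z)$ and $q_K(z)$.

We check condition (2) of Lemma \ref{poly} for $\Sigma=\Gamma$ and the hyperplanes $E_\gamma(z)$. Define
$$D(z)=\bigcup_{Y}\ \bigcap_{\gamma\in\Gamma\setminus Y}E_\gamma(z),$$
where $Y$ ranges over the proper Zariski closed subsets of $\GG$ defined over $\mathbb Q$. There are countably many such $Y$. Since $\GG$ is an irreducible variety, they are closed under finite unions. Thus the union defining $D(z)$ is directed and equals one of its terms. It follows that $D$ is a measurable field of proper subspaces. Moreover, $D(gz)=c(g,z)D(z)$, so $D(z)=\{0\}$ almost everywhere by Lemma \ref{irr}(1).

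By Burnside's theorem, $\Gamma$ spans $M_n(\R)$. So for every non-zero $b\in M_n(\R)$, the Zariski closure of $\{\gamma\in\Gamma:\langle\gamma,b\rangle=0\}$ is a proper subset of $\GG$. It is defined over $\mathbb Q$, being the closure of a set of rational points. Hence $D(z)=\{0\}$ implies condition (2).

By Skorokhod's representation theorem, there are random points $x_k$ with law $\mu$ and $z$ with law $\zeta$, on a common probability space, such that $(x_k,f_k(x_k))\to z$ almost surely. Along a subsequence, the countably many limits in \eqref{angles} hold almost surely at $x=x_k$. As $E_{k,\gamma}(x_k)\to E_\gamma(z)$, the sequence $F_{k,x_k}$ almost surely satisfies all the hypotheses of Lemma \ref{poly}. We conclude that for $\zeta$-almost every $z$ there is a non-zero quasi-polynomial $F_z:L\to\R^m$ such that
$$q_K(z)=[F_z|_K],\quad\text{for all sufficiently large }K\in\mathcal K.$$
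This property determines $F_z$ up to a scalar. It also shows that $F_z$ can be chosen measurably, and that $F_{gz}$ is proportional to $c(g,z)F_z(g^{-1}\,\cdot\,)$.

Let $\mathcal C(z)$ be the set of classes $[P]$ of non-zero polynomial maps which agree with $F_z$ on a coset of some finite index subgroup of $L$. Such cosets are Zariski dense in $M_n(\R)$, so $\mathcal C(z)$ is finite. It is non-empty because $F_z\neq0$, and it depends equivariantly on $z$. For some $d$, the invariant set $Z_d=\{z:\mathcal C(z)\subset\PP(\mathcal P_d)\}$ is non-null. Choose $z\in Z_d$ according to the normalized measure, and then choose $[P]\in\mathcal C(z)$ uniformly. The law of $(x,[P])$ is the required measure.

\medskip
{\bf Step 3.} {\it There are a rational representation $\rho:\GG\to\SL_m$, defined over $\R$ and irreducible over $\CC$, and a measurable map $T:X\to\GL_m(\R)$ with $|\det T|=1$, such that}
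\begin{equation}\label{untwist}
c(\gamma,x)=\pm\,T(\gamma x)\rho(\gamma)T(x)^{-1},\quad\text{for all $\gamma\in\Gamma$ and almost every $x$.}
\end{equation}

Let $W$ be the dual of the space of real polynomials of degree at most $d$ on $M_n(\R)$. Left multiplication gives a rational representation $\pi$ of $\GG$ on $W$. We have $\mathcal P_d=\mathrm{Hom}(W,\R^m)$, and the action in Step 2 becomes
$$\gamma(x,[P])=(\gamma x,[c(\gamma,x)P\pi(\gamma)^{-1}]).$$
Let $\xi$ be an ergodic component of the measure from Step 2 which projects to $\mu$.

The image of $P$ is a non-zero equivariant field of subspaces. By Lemma \ref{irr}(1), $P$ is surjective $\xi$-almost everywhere. The law of $\ker P$ is a $\Gamma$-invariant measure on a Grassmannian of $W$, so $\ker P$ is $\GG$-invariant by Theorem \ref{density}. Therefore $\ker P$ is a $\Gamma$-invariant function of $(x,[P])$, and by ergodicity it equals a fixed subspace $W_0$.

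Identify $W/W_0$ with $\R^m$, and let $\rho$ be the resulting representation. It has determinant $1$ because $\GG$ is connected and semisimple. We may now regard $P$ as an element of $\GL_m(\R)$. If $U\subset\CC^m$ is $\rho$-invariant, then $PU$ is an equivariant field of subspaces. So Lemma \ref{irr}(1) shows that $\rho$ is irreducible over $\CC$.

Write $\xi=\int\delta_x\otimes\xi_x\,d\mu(x)$. Under the measure $\int\xi_x\otimes\xi_x\,d\mu(x)$ on pairs $([P],[P'])$, the law of $[P^{-1}P']$ is invariant under conjugation by $\rho(\Gamma)$. By Theorem \ref{density}, the line $[P^{-1}P']$ is almost surely fixed by $\GG$. Since $\GG$ has no non-trivial characters, $P^{-1}P'$ commutes with $\rho(\GG)$, and it is scalar by Schur's lemma. Thus $\xi_x$ is a point mass $\delta_{[T(x)]}$. Choosing $T$ measurably with $|\det T|=1$, the invariance of $\xi$ gives \eqref{untwist}.

\medskip
{\bf Step 4.} {\it Conclusion.}

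For $r\geq2$, put $H_r=\R^r\rtimes\SL_r(\R)$ and $\mathcal A_r=H_r/(\Z^r\rtimes\SL_r(\Z))$. This is the space of cosets of lattices of covolume $1$ in $\R^r$. It contains $\T^r$ as the closed set of cosets of $\Z^r$. Embed $\Gamma$ in $H_n\times H_m$ by $\gamma\mapsto(\gamma,\rho(\gamma))$, and define
$$\Theta(x)=T(x)^{-1}\theta(x)\in\mathcal A_m,$$
where $\theta(x)$ is viewed as a coset of $\Z^m$. By \eqref{untwist}, $\Theta(\gamma x)=\pm\rho(\gamma)\Theta(x)$. Hence the law of $(x,\pm\Theta(x))$, with an independent uniform sign, is a $\Gamma$-invariant measure on $\mathcal A_n\times\mathcal A_m$.

Choose a finitely generated subgroup $\Gamma_0<\Gamma$ which is Zariski dense in $\GG$ (see \cite[Theorem 3]{Ti72}). It is admissible, so it is ergodic on $X$. Taking an ergodic component, we obtain an ergodic $\Gamma_0$-invariant probability measure $\nu$ which projects to $\mu$ and is concentrated on
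$$\mathcal G=\{(x,\pm\Theta(x)):x\in X\}.$$
By Theorem \ref{BQ}, $\nu$ is concentrated on one orbit of its stabilizer $S<H_n\times H_m$. Let $S^0$ be the identity component of $S$.

The first coordinate of any element of $S$ preserves $X\subset\mathcal A_n$, so $S^0\subset\R^n\times H_m$. The projection $S^0\to\R^n$ is onto, because countably many $S^0$-orbits carry $\nu$ and $\nu$ projects to $\mu$. The identity component of the kernel of this projection preserves almost all conditional measures of $\nu$ over $X$. These are supported on at most two points, and stabilizers of points of $\mathcal A_m$ are discrete. So the kernel is discrete. It follows that the Lie algebra of $S$ is abelian and has the form
$$\{(v,Bv,\beta(v)):v\in\R^n\}\subset\R^n\oplus\R^m\oplus\mathfrak{sl}_m(\R),$$
for linear maps $B$ and $\beta$. Since $\Gamma_0\subset S$ is Zariski dense in $\GG$, we have $Bg=\rho(g)B$ and $\beta(gv)=\rho(g)\beta(v)\rho(g)^{-1}$ for all $g\in\GG$.

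The matrices $\beta(v)$ commute. Their joint eigenvalues form a finite $\GG$-invariant set of linear functionals on $\CC^n$. Since $\GG$ is connected and irreducible on $\CC^n$, these functionals vanish. So the matrices $\beta(v)$ have a non-zero common kernel. It is $\rho$-invariant, and hence $\beta=0$.

Thus $\nu$ is invariant under all translations $(v,Bv)$. By Fubini's theorem, there is a point almost all of whose translates lie in $\mathcal G$. Therefore there are a lattice $\Delta<\R^m$ of covolume $1$ and $b\in\R^m$ such that
\begin{equation}\label{graph}
\Theta(v+\Z^n)=\pm(Bv+b+\Delta),\quad\text{for almost every }v\in\R^n.
\end{equation}
Choose $T_0\in\SL_m(\R)$ with $T_0\Delta=\Z^m$. Replacing $T,\rho,B,b$ by $TT_0^{-1}$, $T_0\rho T_0^{-1}$, $T_0B$, $T_0b$, we may assume that $\Delta=\Z^m$. Then $T(x)\in\GL_m(\Z)$ almost everywhere.

If $B=0$, then $\theta$ takes countably many values on a conull set, contrary to our assumption. So $B$ is a non-zero intertwiner of irreducible representations. Hence $m=n$ and $B$ is invertible over $\R$. For $u\in\Z^n$, \eqref{graph} gives $Bv+Bu+b\in\pm(Bv+b)+\Z^n$ for almost every $v$. The minus sign is possible for only countably many $v$, so $Bu\in\Z^n$. Thus $B\in M_n(\Z)$, and there is a measurable map $\phi:X\to\GL_n(\Z)$ with
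$$\theta(x)=\phi(x)(Bx+b),\quad\text{for almost every }x\in X.$$

It remains to make $\phi$ take values in $\Lambda$. Fix $\gamma\in\Gamma$, and compare linear parts in $\theta(\gamma x)=c(\gamma,x)\theta(x)$ on each non-null set where $\phi(x)$, $\phi(\gamma x)$ and $c(\gamma,x)$ are constant. We get $\phi(\gamma x)B\gamma=c(\gamma,x)\phi(x)B$. So the countably valued map $\psi(x)=\Lambda\phi(x)B\in\Lambda\backslash\GL_n(\mathbb Q)$ satisfies $\psi(\gamma x)=\psi(x)\gamma^{-1}$. A non-null level set of $\psi$ has finitely many $\Gamma$-translates. It is therefore conull, since finite index subgroups of $\Gamma$ are ergodic. Hence there is $\phi_0\in\GL_n(\Z)$ with $\phi(x)\in\Lambda\phi_0$ almost everywhere. Replacing $(B,b)$ by $(\phi_0B,\phi_0b)$ completes the proof. \hfill$\square$

\section{Proofs of Corollaries \ref{B}, \ref{C}, \ref{D} and \ref{E}}

\subsection{Proof of Corollary \ref{B}}
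By ergodicity, there is a measurable map $p:\T^n\to A$ which is the identity on $A$ and satisfies $p(x)\in\Gamma x$ almost everywhere. Put $\tilde\theta=\theta\circ p$. Then $\tilde\theta_*\mu$ is absolutely continuous, and on a conull set we have
\begin{equation}\label{reduction}
x'\in\Gamma x\iff\tilde\theta(x')\in\Lambda\tilde\theta(x).
\end{equation}
Since $\Lambda\curvearrowright\T^m$ is essentially free, the formula $\tilde\theta(\gamma x)=c(\gamma,x)\tilde\theta(x)$ defines a cocycle with values in $\Lambda$.

Suppose that $c$ is not strongly irreducible, and let $\eta:\T^n\to\Prob(\Gr_j(\CC^m))$ be equivariant, with $0<j<m$. Set $\eta'_{\lambda\theta(x)}=\lambda_*\eta_x$ for $x\in A$ and $\lambda\in\Lambda$. This is well defined almost everywhere on $\T^m$. Indeed, if $\lambda\theta(x)=\lambda'\theta(x')$, then $x'=\gamma x$ for some $\gamma\in\Gamma$, and $\lambda=\lambda'c(\gamma,x)$ by freeness. The map $\eta'$ is $\Lambda$-equivariant, so $\int\eta'_y\,d\mu(y)$ is a $\Lambda$-invariant probability measure on $\Gr_j(\CC^m)$. Since $\Lambda$ is admissible, this contradicts Theorem \ref{density}.

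Theorem \ref{A} now gives $m=n$ and an affine map $\alpha(x)=Bx+b$ with $\tilde\theta(x)\in\Lambda\alpha(x)$ almost everywhere. By \eqref{reduction} and Lemma \ref{affine}, we have $B\in\GL_n(\Z)$, $B\Gamma B^{-1}=\Lambda$ and $b\in\Fix(\Lambda)$. Finally, $\theta$ is injective and agrees piecewise with the measure preserving maps $\lambda\alpha$, $\lambda\in\Lambda$. Hence $\mu(A')=\mu(A)$. \hfill$\square$

\subsection{Proof of Corollary \ref{C}}
The fundamental group is trivial by Corollary \ref{B}. The group $\Fix(\Gamma)\rtimes N(\Gamma)$ acts on $\T^n$ by affine maps that normalize $\Gamma$. This gives a homomorphism to $\Out(\cR_\Gamma)$, which is onto by Corollary \ref{B}. An affine map which preserves almost every orbit agrees with an element of $\Gamma$ on a non-null set, hence everywhere. So the kernel is $\Gamma$.

If $\Gamma$ is $\SL_2(\Z)$ or $\GL_2(\Z)$, then $N(\Gamma)=\GL_2(\Z)$. Also $\Fix(\Gamma)=\{0\}$, since $0$ is the only point fixed by both elementary unipotent matrices. \hfill$\square$

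\subsection{Proof of Corollary \ref{D}}
The ``if'' part is clear. For the converse, the Fourier transform identifies $L(\Z^n\rtimes\Gamma)$ with $L^\infty(\T^n)\rtimes\Gamma^*$, where $\Gamma^*$ is the image of $\Gamma$ under inverse transposition. The same holds for $\Lambda$, and both $\Gamma^*$ and $\Lambda^*$ are admissible.

The group $\Gamma$ is non-amenable by Theorem \ref{density}. As a subgroup of a hyperbolic group, it is weakly amenable and bi-exact. By \cite[Theorem 1.1]{PV14b}, the crossed product of any free ergodic probability measure preserving action of such a group has a unique Cartan subalgebra up to unitary conjugacy. By \cite{FM77}, an isomorphism $L(\Z^n\rtimes\Gamma)\cong L(\Z^m\rtimes\Lambda)^t$ therefore yields a stable orbit equivalence of index $t$ between $\Gamma^*\curvearrowright\T^n$ and $\Lambda^*\curvearrowright\T^m$. By Corollary \ref{B}, $t=1$, $m=n$, and $\Gamma^*$ is conjugate to $\Lambda^*$ in $\GL_n(\Z)$. Hence $\Gamma$ is conjugate to $\Lambda$. \hfill$\square$

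\subsection{Proof of Corollary \ref{E}}
If $\theta_*\mu$ has an atom $b$, then $\theta(x)\in\Lambda b$ almost everywhere by ergodicity, and we take $B=0$. So assume that $\theta_*\mu$ has no atoms.

Let $\Gamma_1<\Gamma$ be a free subgroup of finite index. For each free generator $s$, choose a measurable map $c(s,\cdot):\T^2\to\Lambda$ with $\theta(sx)=c(s,x)\theta(x)$. These maps extend to a cocycle of $\Gamma_1$ satisfying $\theta(\gamma x)=c(\gamma,x)\theta(x)$. This does not require $\Lambda$ to act freely on the image of $\theta$.

Suppose that $c$ is not strongly irreducible. Then there is an equivariant map $\eta:\T^2\to\Prob(\PP(\CC^2))$, and $(\theta,\eta)$ is a homomorphism from $\cR_{\Gamma_1}$ to the orbit equivalence relation $\mathcal S$ of
$$\Lambda\curvearrowright\T^2\times\Prob(\PP(\CC^2)).$$
The group $\Lambda$ is discrete in $\GL_2(\CC)$, and $\PP(\CC^2)$ is the quotient of $\GL_2(\CC)$ by a closed solvable subgroup. So $\Lambda\curvearrowright\PP(\CC^2)$ is topologically amenable (see \cite[Section 5.4]{BO08}). Integrating approximately equivariant maps $\PP(\CC^2)\to\Prob(\Lambda)$ shows that the displayed action is topologically amenable too. Choose a quasi-invariant probability measure with respect to which $(\theta,\eta)_*\mu$ is absolutely continuous. By \cite{CFW81}, $\mathcal S$ is hyperfinite on a conull set for this measure.

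On the other hand, $\Gamma_1$ is non-amenable, while the stabilizers of non-trivial characters of $\T^2$ are amenable. So $\Gamma_1\curvearrowright\T^2$ has spectral gap, and is therefore strongly ergodic. A homomorphism from a strongly ergodic equivalence relation to a hyperfinite one sends a conull set into a single class (\cite{JS87}, see also \cite[Appendix A]{HK05}). This contradicts the assumption that $\theta_*\mu$ has no atoms.

Hence $c$ is strongly irreducible. Theorem \ref{A}, applied to $\Gamma_1$, gives $\theta(x)\in\Lambda(Bx+b)$ with $\det B\neq0$. Lemma \ref{affine}(1), applied to $\Gamma$, gives $B\Gamma B^{-1}\subset\Lambda$.

Finally, a Borel reduction from $\cR_\Gamma$ to $\cR_\Lambda$ is a Borel map $\theta$ such that $x'\in\Gamma x$ if and only if $\theta(x')\in\Lambda\theta(x)$. Such a map is countable-to-one, so $\theta_*\mu$ has no atoms. By the above and Lemma \ref{affine}(2), $\Gamma$ and $\Lambda$ are conjugate in $\GL_2(\Z)$. Conversely, a conjugating matrix is a Borel reduction. \hfill$\square$

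\end{document}
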